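# Strong mixing, excess entropy and the Bernoulli property

Claude

*Autonomous unpublished manuscript*

**Abstract.** A strongly mixing stationary process always generates a K-automorphism. We show that the converse fails, even if arbitrary recoding and additional randomness are allowed: there is a smooth volume preserving K-diffeomorphism that is not a factor of any strongly mixing process. This follows from a dichotomy for finite state processes whose excess entropy is $O(\log n)$ along a subsequence. Such a process is either isomorphic to a Bernoulli shift, or bounded away in the $\bar d$ distance from all strongly mixing processes. In particular, within this class, Ornstein's question of whether strong mixing implies the Bernoulli property has a positive answer, with no assumption on the rate of mixing.

## 1 Introduction

The strong mixing condition of Rosenblatt (1956) requires the past of a stationary process to be nearly independent of its entire remote future. It is one of the standard assumptions in the limit theory of dependent sequences.

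Strong mixing depends on how a dynamical system is observed. Smorodinsky (1971) found a partition of a Bernoulli shift that is not strongly mixing, and Weiss (2025) showed that such partitions are generic. It is therefore natural to ask which systems have *some* strongly mixing representation. Bernoulli shifts do. Any system that does is a K-automorphism, because strongly mixing processes have trivial tails. Since not every K-automorphism is Bernoulli (Ornstein, 1973), two questions arise.

1. Is every K-automorphism isomorphic to a strongly mixing process, or at least a factor of one?
2. Is every finite state strongly mixing process isomorphic to a Bernoulli shift?

We know of no previous answer to the first question. The second was posed by Ornstein in the 1970s, and is Question 4 in the survey of Bradley (2005). Friedman and Ornstein (1970) proved the Bernoulli property under the stronger assumption of absolute regularity. Martin (1974) proved it under a superexponential rate of strong mixing, and a related result of Strittmatter also assumes a fast rate (see Section 2.7 of Bradley, 2005).

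We answer the first question in the negative, and the second in the affirmative under an entropy condition. Both answers come from one theorem. Let $X$ be a finite state process with entropy rate $h$ such that
$$H(X_1,\dots,X_n)\le nh+C\log n$$
for some $C$ and infinitely many $n$. We prove that if $X$ is a factor of a strongly mixing process, then $X$ is Bernoulli. The mixing process may have any state space and any rate of mixing, and no entropy condition is imposed on it. We then verify the entropy condition for the smooth non-Bernoulli K-automorphism of Katok (1980).

The proof relies on two earlier tools. One is a covariance inequality for Hilbert space valued variables, due to Dehling and Philipp (1982). We use it to limit an approximate form of the common information of Gács and Körner (1973). The other is the decomposition of a measure into concentrated parts due to Austin (2018). The link between concentration of measure and the Bernoulli property is also well established (see Marton and Shields, 1994). The main additional step here is a telescoping argument over geometrically growing block lengths. It shows that at most scales, a small perturbation of a block removes all but a bounded amount of its information about the past.

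Section 2 collects the definitions and known results that we need. In Section 3 we state and prove the main theorem. In Section 4 we apply it to smooth skew products, using an entropy estimate proved in the Appendix.

## 2 Stationary process preliminaries

All processes are strictly stationary and indexed by $\mathbb Z$. The processes $X$ and $Y$ take values in the same finite set $A$, while $Z$ may take values in any standard Borel space. We write $X_a^b=(X_a,\dots,X_b)$, denote the law of $V$ by $\mathcal L(V)$, and use natural logarithms.

### 2.1 Mixing coefficients and the Bernoulli property

For random variables $V$ and $W$, let
$$\alpha(V,W):=\sup_{B,B'}\big|\mathbb P(V\in B,\,W\in B')-\mathbb P(V\in B)\,\mathbb P(W\in B')\big|.$$
The coefficients $\alpha_Z(m):=\alpha(Z_{-\infty}^0,Z_m^\infty)$ are non-increasing in $m$, and $Z$ is *strongly mixing* if they tend to zero. We call $X$ a *factor* of $Z$ if $X_t=\phi((Z_{t+s})_{s\in\mathbb Z})$ for a measurable map $\phi$.

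**Definition 2.1.** An *$\epsilon$-approximation* of $X$ is a process $Y$, jointly stationary with $X$, such that $\mathbb P(X_0\ne Y_0)\le\epsilon$ and $\alpha_Y(m)\le\epsilon$ for some $m$.

**Lemma 2.2.** *Let $\epsilon>0$. If $X$ is a factor of $Z$, and $\alpha_Z(m)\le\epsilon$ for some $m$, then $X$ has an $\epsilon$-approximation.*

*Proof.* By martingale convergence, for some $w$ there is a function $Y_0$ of $Z_{-w}^w$ with $\mathbb P(X_0\neq Y_0)\le\epsilon$. Define $Y_t$ by shifting. Then $\alpha_Y(m+2w)\le\alpha_Z(m)$. ∎

Let $d_n$ be the normalized Hamming distance on $A^n$. Let $\mathcal F_n$ be the set of functions $f:A^n\to[0,1]$ that are 1-Lipschitz for $d_n$. For laws $\mu,\nu$ on $A^n$, the distance $\bar d(\mu,\nu)$ is the smallest expected value of $d_n$ over all couplings. By Kantorovich duality,
$$\bar d(\mu,\nu)=\max_{f\in\mathcal F_n}\Big|\int f\,d\mu-\int f\,d\nu\Big|.\tag{2.1}$$

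**Definition 2.3.** The process $X$ is *very weak Bernoulli* if
$$\inf_{n\ge1}\ \mathbb E\,\bar d\big(\mathcal L(X_1^n\mid X_{-\infty}^0),\ \mathcal L(X_1^n)\big)=0 .$$

We call a process or a system *Bernoulli* if it is isomorphic to an i.i.d. process, possibly a constant one. We will use the following two results from Ornstein (1974).

**Fact 2.4.** *A very weak Bernoulli process is Bernoulli. A system that is generated by an increasing sequence of Bernoulli factors is Bernoulli.*

### 2.2 Excess entropy

Let $h$ be the entropy rate of $X$. Since $H(X_1^n\mid X_{-\infty}^0)=nh$, the *excess entropy* satisfies
$$\mathcal E(n):=H(X_1^n)-nh=I(X_{-\infty}^0;X_1^n).$$
It is non-negative and non-decreasing, and is also called predictive information (Bialek, Nemenman and Tishby, 2001). Our assumption will be that
$$\liminf_{n\to\infty}\frac{\mathcal E(n)}{\log n}<\infty .\tag{2.2}$$

We also need a measure of dependence that discounts rare events. For $L\ge1$, a finite valued $V$, and an arbitrary $U$, put
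$$\tau_L(U;V):=\mathbb E\sum_v\big(\mathbb P(V=v\mid U)-L\,\mathbb P(V=v)\big)_+ .$$
If $U'$ and $V$ are conditionally independent given $U$, then Jensen's inequality gives
$$\tau_L(U';V)\le\tau_L(U;V).\tag{2.3}$$

### 2.3 Decomposition into concentrated measures

Let $\Sigma$ be a finite set. The *total correlation* $\mathrm{TC}(\mu)$ of a law $\mu$ on $\Sigma^K$ is its relative entropy with respect to the product of its marginals. It is at most the relative entropy of $\mu$ with respect to any other product measure. The next result is Theorem B of Austin (2018), in the form stated in Theorem 1.1 of Austin (2020), with its two parameters taken equal.

**Theorem 2.5 (Austin).** *For every $s>0$ there are $c,\kappa>0$, depending only on $s$, with the following property. Every law $\mu$ on $\Sigma^K$ is a mixture $p_1\mu_1+\dots+p_m\mu_m$ with $m\le c\exp(c\,\mathrm{TC}(\mu))$ and $p_1<s$, such that*
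$$\int e^{\kappa Kf}\,d\mu_j\le\exp\Big(\kappa K\int f\,d\mu_j+\kappa Ks\Big)$$
*for all $j\ge2$ and all $f$ that are 1-Lipschitz for the normalized Hamming distance on $\Sigma^K$.*

Apply this to $f$ and $-f$, and use $e^{|x|}\le e^x+e^{-x}$ and Jensen's inequality. We obtain
$$\int\Big|f-\int f\,d\mu_j\Big|\,d\mu_j\le s+\frac{\log2}{\kappa K}\qquad(j\ge2).\tag{2.4}$$
It will be important that the constants do not depend on $\Sigma$.

## 3 Information bounds and the main dichotomy

In this section we prove the following result.

**Theorem 3.1 (Dichotomy under logarithmic excess entropy).** *Suppose that $X$ satisfies (2.2). Then either $X$ is Bernoulli, or there is an $\epsilon>0$ for which $X$ has no $\epsilon$-approximation. In the second case, every process $Z$ that has $X$ as a factor satisfies $\alpha_Z(m)>\epsilon$ for all $m$.*

Since i.i.d. processes are strongly mixing, this gives a characterization.

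**Corollary 3.2.** *If $X$ satisfies (2.2), the following are equivalent.*

1. *$X$ is Bernoulli.*
2. *$X$ is isomorphic to a strongly mixing process.*
3. *$X$ is a factor of a strongly mixing process.*

*In particular, a finite state strongly mixing process that satisfies (2.2) is Bernoulli.*

For the rest of the section, $X$ satisfies (2.2), $Y$ is an $\epsilon$-approximation of $X$, and $\nu_n:=\mathcal L(Y_1^n)$. The constants below may depend on $X$, but not on $Y$ or $\epsilon$. This allows us to choose $\epsilon$ last.

### 3.1 Information shared by weakly dependent variables

If two variables carry almost the same information about a third, and their mixing coefficient is small, then that information is bounded with high probability.

**Lemma 3.3.** *For all $C,\delta>0$ there are $L\ge1$ and $a>0$ with the following property. If $V$ and $W$ are finite valued, and*
$$I(U;W\mid V)\le C,\qquad I(U;V\mid W)\le C,\qquad\alpha(V,W)\le a,$$
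*then $\tau_L(U;V)\le\delta$.*

*Proof.* Let $\pi=\mathcal L(U)$. Let $p_v$, $q_w$ and $r_{v,w}$ be the densities, with respect to $\pi$, of the laws of $U$ given $V=v$, given $W=w$, and given both. Write $p=p_V(U)$, $q=q_W(U)$ and $r=r_{V,W}(U)$. Since $\mathbb P(V=v\mid U)=\mathbb P(V=v)p_v(U)$, we have
$$\tau_L(U;V)\le\mathbb P(p>L).$$

Now $\mathbb E\log(r/p)=I(U;W\mid V)\le C$, and the negative part of $\log(r/p)$ has mean at most $\mathbb E(p/r)\le1$. The same holds with $q$ in place of $p$. By Markov's inequality, for every $b>0$,
$$\mathbb P\big(\min(p,q)<e^{-b}r\big)\le\frac{2(C+1)}b .$$

Consider the vectors $F_v:=\sqrt{p_v}\,\mathbf 1\{p_v>L\}$ and $G_w:=\sqrt{q_w}$ in the unit ball of $L^2(\pi)$. We have
$$\mathbb E\langle F_V,G_W\rangle\ge\mathbb E\Big[\frac{\sqrt{pq}}r\,\mathbf 1\{p>L\}\Big]\ge e^{-b}\Big(\mathbb P(p>L)-\frac{2(C+1)}b\Big).$$
Also $0\le F_v\le p_v/\sqrt L$, and $\sum_v\mathbb P(V=v)p_v=1$ almost everywhere. Therefore $\langle\mathbb EF_V,\mathbb EG_W\rangle\le L^{-1/2}$.

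Let $m_{vw}:=\mathbb P(V=v,W=w)-\mathbb P(V=v)\mathbb P(W=w)$. For all signs $s_v,t_w$, we have $|\sum m_{vw}s_vt_w|\le4a$. Grothendieck's inequality holds in the real case with a constant smaller than 2 (see Pisier, 2012), so
$$\mathbb E\langle F_V,G_W\rangle-\langle\mathbb EF_V,\mathbb EG_W\rangle=\sum_{v,w}m_{vw}\langle F_v,G_w\rangle\le8a .$$
Up to the constant, this is the inequality of Dehling and Philipp (1982). Combining these bounds,
$$\mathbb P(p>L)\le\frac{2(C+1)}b+e^b\big(L^{-1/2}+8a\big).$$
Take $b=4(C+1)/\delta$, and choose $L$ and $a$ so that the last term is at most $\delta/2$. ∎

### 3.2 Existence of good scales

By a *version of $Y_1^\ell$* we mean a random word $V\in A^\ell$, defined jointly with $X$ on a possibly enlarged probability space, such that
$$\mathcal L(X_1^\ell,V)=\mathcal L(X_1^\ell,Y_1^\ell).$$
In particular $\mathbb E\,d_\ell(X_1^\ell,V)\le\epsilon$. No condition is placed on the relation between $V$ and the other coordinates of $X$. We use this freedom to minimize the information about the past. For $g\ge0$, define
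$$J(g,\ell):=I(X_{-\infty}^{-g};X_1^\ell),\qquad\Psi(g,\ell):=\inf_V\,I(X_{-\infty}^{-g};V),$$
where the infimum is over all versions of $Y_1^\ell$. Both quantities are non-increasing in $g$.

**Lemma 3.4.** *For $g\le g'$ and $\ell\le\ell'$,*
$$0\le\Psi(g,\ell)\le J(g,\ell)\le\mathcal E(\ell),\tag{3.1}$$
$$\Psi(g,\ell)-\Psi(g',\ell)\le J(g,\ell)-J(g',\ell),\tag{3.2}$$
$$J(g,\ell')-J(g,\ell)\le\mathcal E(\ell')-\mathcal E(\ell).\tag{3.3}$$

*Proof.* Put $U=X_{-\infty}^{-g}$ and $U'=X_{-\infty}^{-g'}$. For (3.1), take a version that is conditionally independent of $X$ given $X_1^\ell$, and use the data processing inequality.

For (3.2), start from any version. Redraw it from its conditional law given $(U',X_1^\ell)$, conditionally independently of $X$. The result is a version $V$ with the same value of $I(U';V)$. Since $U'$ is a function of $U$,
$$I(U;V)-I(U';V)=I(U;V\mid U')\le I(U;X_1^\ell\mid U')=J(g,\ell)-J(g',\ell).$$
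Taking the infimum over the initial version gives (3.2).

The left side of (3.3) equals $I(U;X_{\ell+1}^{\ell'}\mid X_1^\ell)$. The right side is the same expression with $X_{-\infty}^0$ in place of $U$, which can only increase it. ∎

Write $e_i:=\mathcal E(3^i)$. By (2.2) and the monotonicity of $\mathcal E$, there are a constant $C_0$ and an infinite set $\mathcal N$ of positive integers such that $e_N\le C_0N$ for all $N\in\mathcal N$. For $k\ge1$, let
$$C_k:=10\big(1+(2k+5)C_0\big).$$
Let $L_k$ and $a_k$ be the constants of Lemma 3.3 for $C=C_k$ and $\delta=9^{-k}$.

**Definition 3.5.** An integer $i\ge k$ is *$k$-good* if there is a version $V$ of $Y_1^{3^i}$ such that
$$\tau_{L_k}\big(X_{-\infty}^{-3^{i-k}};V\big)\le9^{-k}.$$

**Proposition 3.6 (Most scales are good).** *Suppose that $\epsilon\le a_k$. Then for all sufficiently large $N\in\mathcal N$, at most $N/5$ of the integers $1,\dots,N$ fail to be $k$-good.*

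*Proof.* For $i\ge k+1$, put
$$\psi_i:=\Psi(3^{i-k-1},3^i),\qquad j_i:=J(3^{i-k-1},3^i).$$
Fix such an $i$, and let $U=X_{-\infty}^{-3^{i-k}}$. Choose a version $\widetilde Y$ of $Y_1^{3^{i+1}}$ with $I(U;\widetilde Y)\le\psi_{i+1}+1$. Let $V$ be its first third, and $W$ its last third.

The word $V$ is a version of $Y_1^{3^i}$. By joint stationarity, so is $W$ after a shift of time. The gaps between $U$ and these two blocks have lengths $3^{i-k}$ and $3^{i-k}+2\cdot3^i$, both at most $3^{i+1}$. Using (3.2), and then (3.3) with $\ell'=3^{i+k+2}$, we get
$$\begin{aligned}
\min\{I(U;V),I(U;W)\}&\ge\Psi(3^{i+1},3^i)\\
&\ge\psi_i-j_i+J(3^{i+1},3^i)\\
&\ge\psi_i-j_i+j_{i+k+2}-(e_{i+k+2}-e_i).
\end{aligned}$$
On the other hand, $I(U;V,W)\le\psi_{i+1}+1$. By the chain rule, both $I(U;W\mid V)$ and $I(U;V\mid W)$ are at most
$$c_i:=1+(\psi_{i+1}-\psi_i)+(j_i-j_{i+k+2})+(e_{i+k+2}-e_i).$$
In particular, $c_i\ge0$.

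Moreover, $\alpha(V,W)\le\alpha_Y(3^i)\le a_k$ for all large $i$. By Lemma 3.3, every sufficiently large $i$ with $c_i\le C_k$ is $k$-good.

The three differences in $c_i$ telescope. By (3.1), we have $0\le\psi_i\le j_i\le e_i\le e_N$ for $i\le N$. Hence, for large $N\in\mathcal N$,
$$\sum_{i=k+1}^{N-k-2}c_i\le N+e_N+2(k+2)e_N\le\frac{C_kN}{10}.$$
So at most $N/10$ of these terms exceed $C_k$. The number of other indices that we excluded is bounded as $N\to\infty$, and the claim follows. ∎

### 3.3 Concentration at good scales

Bounded information about the past does not by itself give the very weak Bernoulli property, since a single bit may determine a macroscopic feature of a block. We rule out such features in two steps. Each step moves from a good scale to a longer block by the following construction.

Suppose that $i$ is $k$-good. Put
$$\ell=3^i,\qquad g=3^{i-k},\qquad n=3^{i+k},\qquad K=3^k-1,\qquad M_k=L_k^K .$$
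Since $K(\ell+g)\le n$, we can place $K$ intervals $B_1,\dots,B_K$ of length $\ell$ in $\{1,\dots,n\}$, in this order, with $g$ sites between consecutive intervals. They leave a fraction $3^{-k}$ of the sites uncovered.

For $f\in\mathcal F_n$, let $f^\circ(v_1,\dots,v_K)$ be the value of $f$ at the word that has $v_r$ on $B_r$ and a fixed symbol elsewhere. As a function of any one argument, $f^\circ$ belongs to $\mathcal F_\ell$ and has oscillation at most $1/K$.

**Lemma 3.7.** *There is a random vector $\mathbf V=(V_1,\dots,V_K)$, defined jointly with $(X,Y)$, with the following properties.*

1. *$\mathbb E\,d_\ell(V_r,Y_{B_r})\le2\epsilon$ for every $r$, and*
$$\mathbb E|f(X_1^n)-f^\circ(\mathbf V)|\le\epsilon+3^{-k}\qquad\text{for every }f\in\mathcal F_n.\tag{3.4}$$
2. *There is a measure $\mu'$ of mass at least $1-3^{-k}$ such that*
$$\mu'\le\mathcal L(\mathbf V)\qquad\text{and}\qquad\mu'\le M_k\,\nu_\ell^{\otimes K}.\tag{3.5}$$

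*Proof.* Let $V$ be the version in Definition 3.5. Let $U_r$ be the part of $X$ that precedes $B_r$, omitting the last $g$ sites. Draw $V_1,\dots,V_K$ conditionally independently given $(X,Y)$, using for $V_r$ the kernel that depends only on $(U_r,X_{B_r})$ and gives
$$\mathcal L(U_r,X_{B_r},V_r)=\mathcal L(X_{-\infty}^{-g},X_1^\ell,V).$$
Then $\mathbb E\,d_\ell(V_r,X_{B_r})\le\epsilon$, which implies the first part.

The kernels used for $V_1,\dots,V_{r-1}$ depend only on $U_r$. So $V_1^{r-1}$ and $V_r$ are conditionally independent given $U_r$, and (2.3) gives $\tau_{L_k}(V_1^{r-1};V_r)\le9^{-k}$. Define
$$\mu'(v_1,\dots,v_K):=\prod_{r=1}^K\min\big\{\mathbb P(V_r=v_r\mid V_1^{r-1}=v_1^{r-1}),\ L_k\nu_\ell(v_r)\big\}.$$
This satisfies (3.5). The truncation of the $r$th factor removes mass at most $\tau_{L_k}(V_1^{r-1};V_r)$. The total loss is therefore at most $K9^{-k}\le3^{-k}$. ∎

#### 3.3.1 Covering the Lipschitz functions

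The first step shows that, up to a small error, the number of distinct Lipschitz functions is bounded independently of the block length.

**Proposition 3.8 (Covering bound).** *For every $\eta\in(0,1)$ there are positive integers $k$ and $R$ with the following property. If $\epsilon\le\eta/13$ and $i$ is $k$-good, then for $n=3^{i+k}$ the set $\mathcal F_n$ contains an $\eta$-net of at most $R$ elements in $L^1(\nu_n)$.*

*Proof.* Put $s=\eta/13$, and let $c,\kappa$ be as in Theorem 2.5. Choose $k$ so large that $3^{-k}\le s$ and $\log2/(\kappa K)\le s$.

Normalize the measure $\mu'$ of Lemma 3.7 to a probability measure $\mu$. Then $\mu\le2M_k\nu_\ell^{\otimes K}$, so $\mathrm{TC}(\mu)\le\log(2M_k)$. Theorem 2.5, with $\Sigma=A^\ell$, decomposes $\mu$ into $m\le c(2M_k)^c$ parts.

Sort the functions $f\in\mathcal F_n$ into classes according to the integers
$$\Big\lfloor s^{-1}\int f^\circ\,d\mu_j\Big\rfloor,\qquad 2\le j\le m.$$
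There are at most $(1+1/s)^m$ classes, and this is bounded by a number $R$ depending only on $\eta$ and $X$. If $f_1$ and $f_2$ are in the same class, then (2.4) and $p_1<s$ give
$$\int|f_1^\circ-f_2^\circ|\,d\mu\le s+(2s+s+2s)=6s .$$
By the second part of Lemma 3.7, it follows that $\mathbb E|f_1^\circ(\mathbf V)-f_2^\circ(\mathbf V)|\le7s$. Using (3.4) and $\mathbb E\,d_n(X_1^n,Y_1^n)\le\epsilon$, we conclude that
$$\int|f_1-f_2|\,d\nu_n\le7s+2(\epsilon+s)+2\epsilon\le13s=\eta .$$
One function from each class gives the required net. ∎

#### 3.3.2 From covering to concentration

The second step uses strong mixing again, now for a bounded number of Lipschitz functions on each block.

**Proposition 3.9 (Concentration bound).** *Let $k,R\ge1$ and $\eta_k:=3^{-k}/(3KM_k)$. There is an $\epsilon(k,R)>0$ with the following property. Suppose that*

- *$\epsilon\le\epsilon(k,R)$;*
- *$i$ is $k$-good and $\alpha_Y(3^{i-k})\le\epsilon$;*
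- *for $\ell=3^i$, the set $\mathcal F_\ell$ contains an $\eta_k$-net of at most $R$ elements in $L^1(\nu_\ell)$.*

*Then for $n=3^{i+k}$ and every $f\in\mathcal F_n$, there is a constant $c_f\in[0,1]$ such that*
$$\mathbb E|f(X_1^n)-c_f|\le5\cdot3^{-k/2}.$$

*Proof.* Write $\eta=\eta_k$ and $\nu=\nu_\ell$. Let $f_1,\dots,f_R$ be the net, and let $\mathbf V$ be as in Lemma 3.7. For $\xi\in[0,1)$, give each $v\in A^\ell$ the label
$$\lambda(v):=\big(\lfloor f_s(v)/\eta+\xi\rfloor\big)_{1\le s\le R}.$$
There are at most $Q:=(2+1/\eta)^R$ labels.

If $\xi$ is uniformly distributed, two words $v,v'$ receive different labels with probability at most $R\,d_\ell(v,v')/\eta$. By the first part of Lemma 3.7, we can therefore fix $\xi$ so that
$$\mathbb P\big(\lambda(V_r)\ne\lambda(Y_{B_r})\text{ for some }r\big)\le2KR\epsilon/\eta .$$
Since $\alpha_Y(g)\le\epsilon$, the probability of each value of $(\lambda(Y_{B_r}))_{r\le K}$ is within $K\epsilon$ of the product of its marginal probabilities. Hence the law of $(\lambda(V_r))_{r\le K}$ is within $D\epsilon$, in total variation, of the law of the labels under $\nu^{\otimes K}$, where
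$$D:=2KR/\eta+KQ^K .$$
We set $\epsilon(k,R):=3^{-k}/(D+1)$.

Let $\Pi$ denote conditional expectation given $\lambda$ under $\nu$. Since $|f_s-\Pi f_s|\le\eta$, the net property gives
$$\|u-\Pi u\|_{L^1(\nu)}\le3\eta\qquad\text{for all }u\in\mathcal F_\ell .$$
Let $\Pi_r$ be this operator acting on the $r$th argument, and put $\bar f:=\Pi_1\cdots\Pi_Kf^\circ$. This function takes values in $[0,1]$ and depends only on the labels. The operators are contractions, so
$$\|f^\circ-\bar f\|_{L^1(\nu^{\otimes K})}\le\sum_{r=1}^K\|f^\circ-\Pi_rf^\circ\|_{L^1(\nu^{\otimes K})}\le3K\eta .$$
By the second part of Lemma 3.7,
$$\mathbb E|f^\circ(\mathbf V)-\bar f(\mathbf V)|\le3KM_k\eta+3^{-k}=2\cdot3^{-k}.\tag{3.6}$$

Let $c_f:=\int f^\circ\,d\nu^{\otimes K}$. By the Efron–Stein inequality, the variance of $f^\circ$ under $\nu^{\otimes K}$ is at most $1/(4K)\le3^{-k}$. The same bound holds for its conditional expectation $\bar f$. Comparing the laws of the labels, we get
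$$\mathbb E|\bar f(\mathbf V)-c_f|\le3^{-k/2}+D\epsilon .\tag{3.7}$$
Adding (3.4), (3.6) and (3.7) gives
$$\mathbb E|f(X_1^n)-c_f|\le3\cdot3^{-k}+3^{-k/2}+(D+1)\epsilon\le5\cdot3^{-k/2}.\qquad∎$$

### 3.4 Proof of the dichotomy

We now combine three good scales. The first gives a net, the second gives concentration, and the third controls the dependence on the past.

*Proof of Theorem 3.1.* Suppose that $X$ has an $\epsilon$-approximation for every $\epsilon>0$. We show that $X$ is very weak Bernoulli.

Fix $k_3\ge1$, and write $L=L_{k_3}$. We choose the remaining parameters in the following order.

1. Choose $k_2$ so that $\gamma:=5\cdot3^{-k_2/2}$ satisfies $(L+1)\gamma\le3^{-k_3}$.
2. Let $k_1$ and $R$ be given by Proposition 3.8 for $\eta=\eta_{k_2}$.
3. Let $Y$ be an $\epsilon$-approximation of $X$, where
$$\epsilon:=\min\Big\{a_{k_1},\ a_{k_2},\ a_{k_3},\ \frac{\eta_{k_2}}{13},\ \epsilon(k_2,R),\ \frac{3^{-k_3}}{L+1}\Big\}.$$

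We look for an integer $i$ such that $i$ is $k_1$-good, $i+k_1$ is $k_2$-good, and $i+k_1+k_2$ is $k_3$-good. By Proposition 3.6, for large $N\in\mathcal N$ these conditions exclude at most $3N/5$ of the integers $1\le i\le N-k_1-k_2$. So there are arbitrarily large such $i$. Fix one for which $\alpha_Y(3^{i+k_1-k_2})\le\epsilon$.

Put $n=3^{i+k_1+k_2}$ and $g=3^{-k_3}n$. Apply Proposition 3.8 at scale $i$, and then Proposition 3.9 at scale $i+k_1$. For every $f\in\mathcal F_n$, we obtain
$$\mathbb E|f(X_1^n)-c_f|\le\gamma,\qquad\text{and hence}\qquad\int|f-c_f|\,d\nu_n\le\gamma+\epsilon .\tag{3.8}$$

Let $U=X_{-\infty}^{-g}$. Since $i+k_1+k_2$ is $k_3$-good, there is a version $V$ of $Y_1^n$ such that
$$\mathcal L(V\mid U)\le L\nu_n+\zeta_U,$$
where $\zeta_U$ is a positive measure whose mass $|\zeta_U|$ has mean at most $9^{-k_3}$. By (3.8), simultaneously for all $f\in\mathcal F_n$,
$$\big|\mathbb E(f(V)\mid U)-\mathbb Ef(X_1^n)\big|\le L(\gamma+\epsilon)+|\zeta_U|+\gamma .$$
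Using (2.1) and $\mathbb E\,d_n(X_1^n,V)\le\epsilon$, we conclude that
$$\mathbb E\,\bar d\big(\mathcal L(X_1^n\mid U),\mathcal L(X_1^n)\big)\le(L+1)(\gamma+\epsilon)+9^{-k_3}\le3\cdot3^{-k_3}.$$

Extend an optimal coupling to the $g$ coordinates in the gap, using the respective conditional laws. This adds at most $g/(n+g)\le3^{-k_3}$ to the distance. By stationarity,
$$\mathbb E\,\bar d\big(\mathcal L(X_1^{n+g}\mid X_{-\infty}^0),\mathcal L(X_1^{n+g})\big)\le4\cdot3^{-k_3}.$$
As $k_3$ was arbitrary, $X$ is very weak Bernoulli, and so it is Bernoulli by Fact 2.4. The last statement of the theorem follows from Lemma 2.2. ∎

## 4 Case study

We now apply the dichotomy to a class of smooth systems. Let $T$ be a hyperbolic automorphism of the torus $\mathbb T^2$, and let $\varphi:\mathbb T^2\to\mathbb R$ be smooth. Let $(S_t)$ be a smooth volume preserving flow on a compact Riemannian manifold $\mathcal M$. We assume that its derivatives grow at most polynomially, that is, for some $C,p>0$,
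$$\|DS_t\|\le C(1+|t|)^p\qquad\text{for all }t\in\mathbb R.\tag{4.1}$$
The skew product
$$F(x,y):=\big(Tx,\ S_{\varphi(x)}y\big)\tag{4.2}$$
is a diffeomorphism of $\mathbb T^2\times\mathcal M$ that preserves the normalized volume.

The horocycle flow $(u_t)$ of a compact hyperbolic surface satisfies (4.1) with $p=2$, and so does its Cartesian square $u_t\times u_t$. Ratner (1979) proved that this square is not loosely Bernoulli. This leads to the following example, due to Katok (1980).

**Fact 4.1.** *For $S_t=u_t\times u_t$ and a suitable smooth function $\varphi$, the diffeomorphism (4.2) is a K-automorphism that is not Bernoulli.*

The next theorem answers the first question of the Introduction.

**Theorem 4.2.** *Let $F$ be a skew product (4.2) that satisfies (4.1). If $F$ is not Bernoulli, then there is an $\epsilon>0$ such that every stationary process $Z$ having $F$ as a factor satisfies*
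$$\alpha_Z(m)>\epsilon\qquad\text{for all }m\ge1 .$$
*In particular, there is a smooth volume preserving K-diffeomorphism of a compact manifold that is not a factor of any strongly mixing process, and so has no strongly mixing generator.*

*Proof.* Let $\mathcal P$ be a generating Markov partition for $T$. Let $\mathcal Q_1,\mathcal Q_2,\dots$ be successively finer finite partitions of $\mathcal M$, with piecewise smooth boundaries and with diameters tending to zero. Let $X^{(j)}$ be the process generated by $F$ and the partition $\mathcal P\times\mathcal Q_j$.

These processes define an increasing sequence of factors that generates $F$. By Fact 2.4, some $X^{(j)}$ is not Bernoulli. It satisfies (2.2) by Lemma A.1 in the Appendix. Any process that has $F$ as a factor also has $X^{(j)}$ as a factor, so Theorem 3.1 gives the first statement. The second follows from Fact 4.1. ∎

The same $\epsilon$ works for every $Z$. Thus neither recoding nor additional randomness can bring the limiting mixing coefficient of Katok's example close to zero. Since the conclusion passes to extensions, it also holds for the product of this example with any other K-automorphism.

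## Conclusion

We have shown that having a strongly mixing representation is strictly stronger than the Kolmogorov property, even for smooth systems. For processes with logarithmic excess entropy, it is equivalent to the Bernoulli property. The same equivalence holds for skew products of hyperbolic toral automorphisms with flows of polynomial growth.

Our answer to Ornstein's question is limited to processes that satisfy (2.2), and we have not proved that the logarithmic order is optimal. It enters only in Proposition 3.6, where it bounds the average information gained or lost per scale. The method therefore does not decide whether the $T,T^{-1}$ transformation of Kalikow (1982), whose natural generator has excess entropy of order $\sqrt n$, is a factor of a strongly mixing process.

## Appendix

### Estimating the excess entropy

We use the notation of Section 4, and two standard properties of a generating Markov partition $\mathcal P$ (Adler and Weiss, 1970). First, the sequence $(P_t)$ of cells containing $T^tx$ is a stationary Markov chain. Second, the atoms of $\bigvee_{|t|\le m}T^{-t}\mathcal P$ have diameter exponentially small in $m$.

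**Lemma A.1.** *Assume (4.1), and let $\mathcal Q$ be a finite partition of $\mathcal M$ with piecewise smooth boundaries. Then the process $X$ generated by $F$ and $\mathcal P\times\mathcal Q$ satisfies $\mathcal E(n)=O(\log n)$.*

*Proof.* For $t\ge1$, the second coordinate of $F^t(x,y)$ is
$$y_t=S_{\varphi_t(x)}y,\qquad\text{where }\varphi_t(x):=\sum_{s=0}^{t-1}\varphi(T^sx).$$
Write $X_t=(P_t,Q_t)$, where $Q_t$ is the cell of $\mathcal Q$ containing $y_t$.

Let $D=p+3$. Choose $m=O(\log n)$ so that the atoms of $\bigvee_{|t|\le m}T^{-t}\mathcal P$ have diameter at most $n^{-D}$. Divide $\mathcal M$ into $n^{O(1)}$ sets of diameter at most $n^{-D}$. Let $\Theta$ consist of $P_{-m}^{n+m}$ and the index of the set containing $y$. If $h_0$ is the entropy rate of the Markov chain $(P_t)$, then
$$H(\Theta)\le\log|\mathcal P|+(n+2m)h_0+O(\log n)=nh_0+O(\log n).$$

Suppose that $(x,y)$ and $(x',y')$ have the same value of $\Theta$. For $1\le t\le n$, we have $|\varphi_t(x)-\varphi_t(x')|=O(n^{1-D})$ and $|\varphi_t(x)|=O(n)$. The flow has bounded speed and satisfies (4.1), so
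$$\operatorname{dist}(y_t,y_t')=O(n^{1-D})+O(n^{p-D})=O(n^{-2}).$$

Choose one representative point for each value of $\Theta$, and use its itinerary to predict $Q_1^n$. The prediction can be wrong at time $t$ only if $y_t$ is within $O(n^{-2})$ of a boundary of $\mathcal Q$. Since $y_t$ is distributed according to the normalized volume, this has probability $O(n^{-2})$. The whole prediction is thus wrong with probability $O(1/n)$, and Fano's inequality gives
$$H(Q_1^n\mid\Theta)\le\log2+O(1/n)\cdot n\log|\mathcal Q|=O(1).$$
Hence $H(X_1^n)\le nh_0+O(\log n)$. The entropy rate of $X$ is at least $h_0$, and the result follows. ∎
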